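\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\fu}{\mathfrak u}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Knots of large genus in $\CP\#\CP$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that topologically slice knots can have arbitrarily large smooth genus
in $\CP\#\CP$, with no restriction on the homology class of the surface. The
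proof rests on a bound for the self-intersection number of immersed surfaces,
obtained from Real $\mathrm U(2)$--monopoles.
\end{abstract}

\section{Introduction}

An old observation of Norman \cite{No} is that every knot bounds a smooth disc
in a punctured $S^2\times S^2$, and the same is true of $\CP\#\CPb$. For locally
flat discs it is true of every closed, simply connected $4$--manifold with
$b_2\ge2$, as shown by Kasprowski, Powell, Ray and Teichner \cite{KPRT}. On the
other hand, Marengon, Miller, Ray and Stipsicz \cite{MMRS} proved that the
smooth genus of knots in $\CP$ is unbounded. Among the standard simply connected
$4$--manifolds with $b_2\le2$ this leaves, up to orientation, only $\CP\#\CP$.
The new difficulty there is that infinitely many homology classes are primitive.
The bounds from branched coverings \cite{Br,Gi} need a divisible class, while
those from knot Floer homology \cite{OS2} say nothing once the class is large.
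(See \cite{DL} for a survey of closed surfaces in this manifold.) In this paper
we obtain an obstruction in the large primitive classes and use it to show that
the genus is unbounded in $\CP\#\CP$ too.

For a closed, oriented, smooth $4$--manifold $X$ let $X^\circ$ be the complement
of an open ball. If $K$ is a knot in $\partial X^\circ=S^3$, let $g_X(K)$ be the
least genus of a compact, connected, oriented surface smoothly embedded in
$X^\circ$ with boundary $K$. Let $K_p$ be the connected sum of $p$ copies of the
untwisted, negatively clasped Whitehead double of the left-handed trefoil. This
knot has Alexander polynomial $1$ and is therefore topologically slice.

\begin{thm}\label{thm:knots}
For every $g$, the set of positive integers $p$ such that
\[g_{\CP\#\CP}(K_p)\le g\]
has density zero. In particular, $g_{\CP\#\CP}$ is unbounded on topologically
slice knots.
\end{thm}

The gauge theory enters through the following inequality.

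\begin{thm}\label{thm:ineq}
Let $X$ be a closed, connected, oriented, smooth $4$--manifold with
$H_1(X;\Z)=0$ whose intersection form is positive definite of rank $2$. Suppose
a primitive class $a\in H_2(X;\Z)$ is represented by a smoothly immersed, closed,
connected, oriented surface of genus $g$ whose only singularities are $p$
positive double points. Then
\[a^2\le4p+8g+18.\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
Let $X=\CP\#\CP$ and suppose $K_p$ bounds a surface of genus $g$ in the class
$a$. Set $n=a^2$. Seen from the deleted ball, the knot is the mirror image $J$
of $K_p$. By \cite{HKL} the knot Floer complex of $J$ agrees with that of
$T_{2,2p+1}$ up to an acyclic summand, so
\[\tau(J)=p,\qquad V_j(J)\ge(p-j)/2\quad\text{for $j\ge0$}.\]
If $a=0$ then $p\le g$ by \cite[Theorem~1.1]{OS2}. Now let $a\ne0$. We claim that
\begin{equation}\label{eq:lower}
n\ge4p-4g-4.
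\end{equation}

Remove from $X^\circ$ a thin neighbourhood of a wedge of two projective lines.
What remains of the surface is a connected cobordism in $S^3\times[0,1]$ from
$J$ to a link. After reordering and sliding its bands (cf.\ \cite{KSS}), it
consists of a cobordism of genus $g$ from $J$ to a knot $J'$, followed by a
planar one. Hence $X$ contains the trace of $n$--surgery on $J'$, with generator
$a$. The complement of the trace, with orientation reversed, is a negative
definite manifold with $b_2=1$ bounded by $S^3_n(J')$.

Let $c\in H^2(X;\Z)$ be characteristic with $c\cdot a=n-2j$, where
$0\le j\le n/2$. By \cite{NW}, the correction term of $S^3_n(J')$ in the induced
spin$^c$ structure is $((n-2j)^2-n)/4n-2V_j(J')$. The inequality
$c_1^2+b_2\le4d$ for negative definite fillings \cite[Theorem~9.6]{OS1} therefore
reads
\[c^2-2\ge8V_j(J').\]
Identify $H^2(X;\Z)$ with $\Z^2$ and take $c=a-e$, where $e$ has entries in
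$\{0,\pm1\}$ and $e\cdot a\ge0$. Then $e\cdot a=2j\le n$ and $c^2-2\le n-4j$.
Moreover,
\[V_j(J)\le V_j(J')+V_0(J\#{-J'})\le V_j(J')+\lceil g/2\rceil\]
by \cite[Proposition~6.1]{BCG} and \cite[Theorem~2.3]{Ra}. Thus
$n-4j\ge4(p-j)-4(g+1)$, which is \eqref{eq:lower}.

Suppose $a$ is divisible by a prime $q$. The Levine--Tristram signatures of $K_p$
vanish, so the inequality of Viro and Gilmer \cite{Gi} becomes
\[\left|2-2n\,j(q-j)/q^2\right|\le2+2g,\qquad0<j<q.\]
Taking $j=\lfloor q/2\rfloor$ gives $n\le9+9g/2$. By \eqref{eq:lower} this can
happen for only finitely many $p$.

Finally, suppose $a$ is primitive. Changing $p$ positive crossings unknots $J$,
so the surface can be closed up by an immersed disc with $p$ positive double
points. Theorem~\ref{thm:ineq} and \eqref{eq:lower} show that the interval
\[[4p-4g-4,\;4p+8g+18]\]
contains $n$, a sum of two squares. By Landau's theorem such numbers have density
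zero. Since the length of the interval does not depend on $p$, the theorem
follows.
\end{proof}

{\bf Remarks.} {\bf(i)} This argument needs the coefficient of $p$ in
Theorem~\ref{thm:ineq} to be no larger than $4$, for every $g$. The values $8$
and $18$ play no role, and we have not tried to optimize them.

{\bf(ii)} Because it depends on gaps between sums of two squares, the argument
does not decide whether the genus of $K_p$ tends to infinity along the whole
sequence.

{\bf(iii)} The hypothesis on the rank ensures that the complement of the surface
has $b^+=1$. We prove nothing here about definite manifolds of higher rank.

\medskip

Section~\ref{sec:real} reviews the mod~$2$ invariants of $4$--manifolds with
involution, and Section~\ref{sec:fredholm} contains two lemmas on Fredholm maps.
In Sections~\ref{sec:moduli} and \ref{sec:large} we study Real
$\mathrm U(2)$--monopoles with two spinors. Such moduli spaces need not be
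compact, even after allowing for bubbling, but a large perturbation separates off
a compact piece. Changing the sign of one spinor defines an involution of this
piece whose fixed points are pairs of Abelian monopoles. In
Section~\ref{sec:red} we count these modulo $2$ and find that extremal basic
classes cannot be far apart. Section~\ref{sec:double} joins two copies of the
complement of the surface, blown up, through a blown-up ruled surface. The
resulting manifold has an involution whose anti-invariant cohomology has $b^+=1$.
Theorem~\ref{thm:ineq} is proved in Section~\ref{sec:proof}, by showing that its
failure would produce extremal classes too far apart.

Several ingredients have appeared elsewhere. The use of non-Abelian monopoles to
find relations among Seiberg--Witten invariants is due to Pidstrigach--Tyurin
\cite{PT} and Feehan--Leness \cite{FL}, and large perturbations were introduced
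by Taubes \cite{Ta}. For compactness questions with several spinors see
\cite{HW,Th}, and for localization with respect to the symmetries of the spinors
see \cite{DGP}. The algebraic counterpart of our moduli space is a Quot scheme,
where products of Seiberg--Witten invariants arise in the same way \cite{Li}.
Our treatment of double points and negative spheres follows Fintushel--Stern
\cite{FS}. The fact that a ruled surface can lose its second Betti number when
the coefficients are twisted was used by Fr\o yshov \cite{Fr} and Nakamura
\cite{Na}.

\section{Real Seiberg--Witten invariants}\label{sec:real}

Most of this section is background, for which we refer to \cite{Ba,TW}.

Until the end of Section~\ref{sec:red}, $M$ will be a closed, connected,
oriented, smooth $4$--manifold with $H_1(M;\Z)=0$, and $\iota$ an orientation
preserving involution of $M$ whose fixed point set is a non-empty surface. Set
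\[\Lambda:=\{x\in H^2(M;\Z)\mid\iota^*x=-x\},\qquad\beta:=b^+(M)-1.\]
We assume that the intersection form on $\Lambda$ has exactly one positive
eigenvalue, and that $\Lambda$ contains a characteristic element of $H^2(M;\Z)$.
Fix an invariant metric and an anti-invariant, self-dual harmonic form $\omega$
with $\int\omega^2=1$.

{\bf(I)} A \emph{Real} structure on a Hermitian bundle is an antilinear,
isometric, involutive lift of $\iota$. For spinor bundles it is required to
respect Clifford multiplication. Sections, connections and bundle maps are called
Real if they are preserved by these lifts. Under our assumptions, the first Chern
class identifies the isomorphism classes of Real line bundles with $\Lambda$, and
those of Real spin$^c$ structures with the characteristic elements lying in
$\Lambda$.

Let $S^\pm$ be the spinor bundles of a Real spin$^c$ structure with a fixed Real
spin$^c$ connection, or a direct sum of two such. For a unitary connection $A$
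in a Hermitian bundle $E$, the Weitzenb\"ock formula on $S^+\otimes E$ has the
form
\[D_A^*D_A=\nabla_A^*\nabla_A+\rho(F_A^+)+\mathcal R,\]
where $\mathcal R$ is independent of $A$. Define $\mu(\Psi)\in\Omega^+(\fu(E))$
by $\la\mu(\Psi),\phi\ra=\la\rho(\phi)\Psi,\Psi\ra$ and consider the equations
\begin{equation}\label{eq:mono}
D_A\Psi=0,\qquad F_A^+=\mu(\Psi)+(\eta-it\omega)1_E.
\end{equation}
Here $t\in\mathbb R$, and $\eta$ is a smooth, imaginary, anti-invariant self-dual
form with $|\eta|\le1$. Integrating the Weitzenb\"ock formula and substituting
for $\mu(\Psi)$ gives
\begin{equation}\label{eq:energy}
\|\nabla_A\Psi\|_2^2+\tfrac12\|F_A^+\|_2^2\le
2\pi t\,c_1(E)\cdot\omega+C(1+\|\Psi\|_2^2),
\end{equation}
with $C$ independent of $E$, $t$ and $\eta$.

Now take a single spin$^c$ structure, let $E$ be a Real line bundle, and set
$c:=c_1(S^+)+2c_1(E)$. The maximum principle and \eqref{eq:energy} yield:

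\begin{lemma}\label{lem:abelian}
There is a constant $C_0$, independent of $E$, $t$ and $\eta$, such that any
solution with $|t|\ge1$ satisfies $\|\Psi\|_2^2\le C_0|t|$ and
$\operatorname{sign}(t)\,c\cdot\omega\ge-C_0$.\qed
\end{lemma}

The Real gauge group is homotopy equivalent to $\{\pm1\}$, so the orbit space
$\cB^*$ of Real pairs $(A,\Psi)$ with $\Psi\ne0$ has the homotopy type of
$\RP^\infty$. Solutions with $\Psi=0$ occur for just one value of $t$, which
differs from $2\pi c_1(E)\cdot\omega$ by a bounded amount. For any larger $t$ and
generic $\eta$, the Real solutions form a closed submanifold of $\cB^*$ of
dimension
\[d(c):=\tfrac18(c^2-\sigma(M))-1.\]
Its class in $H_{d(c)}(\cB^*;\Z/2)$ is an invariant $\SW(c)\in\Z/2$, understood
to be zero if $d(c)<0$. If $d(c)\ge0$, the wall-crossing formula says that the
class changes by $1$ as $t$ passes the exceptional value.

\begin{lemma}\label{lem:minimal}
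Let $w\in\Lambda$ satisfy $w^2>0$ and $w\cdot\omega>0$. Then the function
$c\mapsto c\cdot w$ attains a minimum on the set $\{c\mid\SW(c)=1\}$, at finitely
many points.
\end{lemma}

The classes at which it does so will be called \emph{$w$--minimal}.

\begin{proof}
Adding a large multiple of $2w$ to any characteristic element we obtain a class
with $d(c)\ge0$ and $c\cdot\omega>C_0$. It has no solutions for $t\le-1$, so
$\SW(c)=1$. Every class with $\SW(c)=1$ satisfies $c\cdot\omega\ge-C_0$ and
$c^2\ge\sigma(M)+8$. Any limiting direction of such classes therefore lies in the
closed forward light cone, where the product with $w$ is strictly positive. Thus
$c\cdot w\to\infty$ along any sequence of distinct such classes.
\end{proof}

{\bf(II)} We call $T\in\Lambda$ a \emph{sphere class} if either
\begin{itemize}
\item $T$ is the class of an embedded sphere of negative square on which $\iota$
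acts as a reflection, or
\item $T=y-\iota_*y$, where $y$ is the class of an embedded sphere of negative
square which is disjoint from its image under $\iota$.
\end{itemize}

\begin{lemma}\label{lem:spheres}
Let $T$ be a sphere class and $c'=c+2kT$, where $k\in\Z$. If $d(c)\ge0$ and
$d(c')\ge0$ then $\SW(c)=\SW(c')$.
\end{lemma}

\begin{proof}
This is the neck-stretching argument of \cite{FS}, carried out equivariantly. An
invariant tubular neighbourhood $U$ of the sphere or spheres has an invariant
metric of positive scalar curvature which is a product near the boundary lens
spaces. Attach cylindrical ends to $U$ and to its complement $M_0$. Replace
$\omega$ in \eqref{eq:mono} by a compactly supported, anti-invariant self-dual
form on $M_0$ that has positive inner product with the corresponding $L^2$
harmonic form. For a fixed large $t$ and all long necks, this perturbation lies
in the chamber defining $\SW$, for both $c$ and $c'$.

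The two Real spin$^c$ structures are isomorphic over $M_0$. They therefore give
the same moduli space $R$ there, which generically is a closed manifold
consisting of irreducibles. Over $U$ there is one Real solution up to gauge. It
is reducible, and its Dirac operator is injective. By the gluing theorem, the
moduli space over $M$ is the zero set of a section of the bundle over $R$
associated to the Real part of the cokernel of this operator. Since the gauge
transformation $-1$ acts as $-1$ on the cokernel, the bundle is a sum of copies
of the tautological real line bundle. Let $x$ be the first Stiefel--Whitney class
of the latter. Then both invariants equal $\la x^{\dim R},[R]\ra$.
\end{proof}

\section{Two lemmas on Fredholm maps}\label{sec:fredholm}

Here and in Section~\ref{sec:red} we use \v Cech cohomology with coefficients in
$\Z/2$. If a locally compact space $Z$ is an $n$--manifold near a point $z$, then
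$z$ defines a \emph{point class} in $H^n_c(Z)$.

Let $\cN$ be a metrizable space and $Q$ a separable Hilbert space. We call a
continuous map $\pi:\cN\to Q$ a \emph{stratified Fredholm map of index $n$} if
the following hold.
\begin{itemize}
\item Every point has a closed neighbourhood on which $\pi$ is proper.
\item There are closed subsets $\cN=\cN^0\supset\cN^1\supset\cdots$ with empty
intersection such that each $\cN^j\setminus\cN^{j+1}$ is a separable Hilbert
manifold on which $\pi$ is a smooth Fredholm map of index $n-2j$.
\end{itemize}

\begin{lemma}\label{lem:parity}
Let $\pi$ be such a map and $Z:=\pi^{-1}(0)$. Let $z_1,\dots,z_k$ be distinct
points of $Z\setminus\cN^1$ at which $\pi$ is a submersion. If their point
classes add up to zero in $H^n_c(Z)$, then $k$ is even.
\end{lemma}

\begin{proof}
The sum already vanishes in the compactly supported cohomology of a relatively
compact open subset of $Z$. Hence there is an open set $\Omega\subset\cN$
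containing the $z_i$ such that $\pi$ is proper on $\bar\Omega$ and the sum
vanishes in $H^n(Z\cap\bar\Omega,Z\cap\partial\Omega)$. Choose disjoint
neighbourhoods $B_i\times D\subset\Omega$ of the $z_i$ on which $\pi$ is the
projection, where $B_i$ is a closed $n$--ball and $D$ a closed ball about
$0\in Q$.

Let $Z_\delta$ be the part of $\bar\Omega$ where $|\pi|\le\delta$. For small
$\delta$, the generators of the groups $H^n(B_i,\partial B_i)$ define a class in
$H^n(Z_\delta,Z_\delta\cap\partial\Omega)$ whose restriction to each fibre of
$\pi$ is a sum of $k$ point classes. By properness and the continuity of \v Cech
cohomology, this class is zero when $\delta$ is small enough.

By the Sard--Smale theorem there is a common regular value $q$ for all strata
with $|q|<\delta$. The space $Z':=\pi^{-1}(q)\cap\Omega$ is the union of an open
$n$--manifold $Z''$ and a closed subset consisting of finitely many manifolds of
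dimension at most $n-2$. Therefore $H^n_c(Z'')\to H^n_c(Z')$ is an isomorphism.
So $k$ point classes add up to zero in $H^n_c(Z'')$, and $k$ is even.
\end{proof}

\begin{lemma}\label{lem:thicken}
Let $\pi:\cF\to Q$ be a smooth Fredholm map from a separable Hilbert manifold.
Suppose $0$ is a regular value and that $R:=\pi^{-1}(0)$ is compact and
null-homologous modulo $2$ in $\cF$. Then there is a finite-dimensional subspace
$V_1\subset Q$ such that, for every finite-dimensional $V\supset V_1$, the Thom
class of $(V,V\setminus0)$ pulls back to zero in $H^*_c(\pi^{-1}V)$.
\end{lemma}

\begin{proof}
Choose a singular chain bounding $R$ and a finite-dimensional $V_0$ such that
$\cF\to Q/V_0$ is a submersion near this chain. By means of a horizontal
distribution we can lift all segments of length less than some $\delta>0$
starting from points of the chain. Choose $V_1\supset V_0$ so that the image of
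the chain under $\pi$ lies within distance less than $\delta$ of $V_1$. Lifting
the perpendiculars to $V_1$ deforms the chain, relative to $R$, into the part of
$\pi^{-1}V_1$ where $\pi$ is transverse to $V_0$.

Thus $R$ is null-homologous in the open subset of $\pi^{-1}V$ where $\pi$ is
transverse to $V$. This subset is a manifold in which $R$ is Poincar\'e dual to
the class in question.
\end{proof}

\section{$\mathrm U(2)$--monopoles with two spinors}\label{sec:moduli}

Fix characteristic elements $\kappa_1,\kappa_2\in\Lambda$ with
$d(\kappa_1)=d(\kappa_2)=0$, and a class $\xi\in\Lambda$. Let
$S^\pm=S_1^\pm\oplus S_2^\pm$, where $S_1,S_2$ are the Real spin$^c$ structures
with Chern classes $\kappa_1-2\xi$ and $\kappa_2$. For $j\ge0$ let $E_j$ be the
Hermitian bundle of rank $2$ with
\[c_1(E_j)=\xi,\qquad c_2(E_j)=-j.\]
We study \eqref{eq:mono} on these bundles, writing $\Psi=(\Psi_1,\Psi_2)$.

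We will need perturbations which do not vanish at the zeros of the spinor, and
for this reason we introduce an auxiliary field. Fix an integer $\nu\ge1$ and set
$H:=S^+\oplus\C^\nu\oplus\C^\nu$. Let $P$ be the Hilbert space of Real triples
$q=(u,v,k)$ of class $L^2_{10}$, where
\[u:H\to S^-,\qquad k:S^+\to\C^\nu\oplus\C^\nu\]
are bundle maps and $v$ is a self-dual form with values in $\fu(H^*)$. Given
$(A,\Psi)$ of class $L^2_{11}$ and $q\in P$, define $\Phi$ by
\begin{equation}\label{eq:aux}
(\nabla_A^*\nabla_A+1)\Phi=k\Psi.
\end{equation}
Then $\Theta:=(\Psi,\Phi)$ is a section of $H\otimes E_j$, which we also regard
as a map $H^*\to E_j$. The perturbed equations are
\begin{equation}\label{eq:pert}
D_A\Psi=u\Theta,\qquad
F_A^+=\mu(\Psi)+(\eta-it\omega)1+\Theta v\Theta^*.
\end{equation}
For $q=0$ they reduce to \eqref{eq:mono}, whatever the value of $\nu$.

We call a solution \emph{admissible} if $\Psi_1\ne0$, $\Psi_2\ne0$, and
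$\Psi:(S^+)^*\to E_j$ is surjective at some point. An admissible solution has
trivial stabilizer. We call it \emph{Real} if it is gauge equivalent to the
conjugate of its pull-back by $\iota$. The equivalence is then unique, and so is
a Real structure on $E_j$ preserving the solution. Let $\cM$ be the set of gauge
equivalence classes of Real admissible solutions $(A,\Psi,q)$ on all the bundles
$E_j$, and let $\pi:\cM\to P$ be the projection.

\begin{prop}\label{prop:moduli}
For any $t$ and $\eta$ there is a metric on $\cM$ for which $\pi$ is a stratified
Fredholm map of index
\[r:=\tfrac12\,\xi\cdot(\kappa_2-\kappa_1)-\beta,\]
the $j$'th stratum consisting of the solutions on $E_j$.
\end{prop}

The topology will not record the positions of bubbles. This is what gives the
lower strata codimension at least $2$.

\begin{proof}
(i) We first show that the strata are manifolds. Regard $\Phi$ as an unknown and
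\eqref{eq:aux} as one of the equations, and ignore the Real conditions for the
moment. Let $(\chi,\phi,\lambda)$ be $L^2$--orthogonal to the image of the
linearization, the components corresponding to the Dirac equation, the curvature
equation and \eqref{eq:aux}. Varying $q$ shows that all three vanish on the
non-empty open set where $\Psi$ is surjective. Varying $A$, $\Psi$ and $\Phi$
gives
\[|D_A^*\chi|+|d_A^*\phi|+|\nabla_A^*\nabla_A\lambda|
\le C(|\chi|+|\phi|+|\lambda|+|d_A\lambda|).\]
Hence $\zeta:=(\chi,\phi,\lambda,d_A\lambda)$ satisfies
$|\mathcal D\zeta|\le C'|\zeta|$ for an operator $\mathcal D$ of Dirac type, and
$\zeta=0$ by unique continuation. The linearization is therefore surjective. By
averaging, so is its Real part. The slice theorem now shows that each stratum is
a Hilbert manifold on which $\pi$ is Fredholm.

(ii) The index of $\pi$ is half the sum of the index of the full deformation
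complex and the Lefschetz number of the involution on that complex. The Dirac
operators contribute nothing to the Lefschetz number, because the involution is
antilinear. Along the fixed surface, $\fu(E_j)$ splits into real eigenbundles of
ranks $1$ and $3$. Their complexifications have no rational first Chern class,
so by the Atiyah--Singer fixed point formula the Lefschetz number depends neither
on $j$ nor on the Real structure of $E_j$. When $j$ increases by one, the full
instanton index drops by $8$ and the real index of each of the two Dirac
operators rises by $2$. So the index of $\pi$ drops by $2$.

For $j=0$ we may compute using a sum of Real line bundles with Chern classes
$\xi$ and $0$. The Real part of a complex linear operator has index equal to the
complex index of that operator. The four Dirac operators belong to the classes
$\kappa_1$, $\kappa_2$, $\kappa_1-2\xi$, $\kappa_2+2\xi$, and together contribute
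\[4+\xi^2+\tfrac12\,\xi\cdot(\kappa_2-\kappa_1).\]
Each diagonal entry of the connection contributes $-1$, and the off-diagonal
entry contributes $-\xi^2-1-b^+(M)$. The total is $r$.

(iii) Consider a sequence of solutions for which $q_n$ converges and
$\|\Psi_n\|_8$ is bounded. By Kato's inequality $\|\Phi_n\|_8$ is bounded too.
The Weitzenb\"ock formula and the equations give
\[\Delta|\Theta_n|^2+|\nabla\Theta_n|^2\le C(1+|\Theta_n|^2)|\Theta_n|^2.\]
The potential $1+|\Theta_n|^2$ is bounded in $L^4$, so Moser iteration bounds
$\Theta_n$ in $L^\infty$. It follows that $\nabla\Theta_n$ is bounded in $L^2$
and $F^+_{A_n}$ in $L^\infty$. By the Chern--Weil formula, $j$ and
$\|F_{A_n}\|_2$ are bounded.

As in \cite[Section~4.4]{DK} and \cite{FL}, Uhlenbeck's gauge fixing theorem and
elliptic regularity now provide a subsequence with constant $j$ that converges
modulo gauge in $L^2_{11,\mathrm{loc}}$ away from finitely many points, at which
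curvature concentrates. The limiting connection has curvature in $L^2$, so it
extends over these points as an $L^2_1$ connection \cite{Uh}. Since $F^+$ is
bounded, it is of class $L^s_1$ for all $s<\infty$ in a local Coulomb gauge. The
limit of $\Theta_n$ is bounded and solves the equations weakly across the points.
We obtain a solution of \eqref{eq:aux} and \eqref{eq:pert} on a bundle $E_{j'}$.
Because $F^+_{A_n}$ converges in $L^2$, the Chern--Weil formula shows that
$j'\ge j$, and that no curvature concentrates if $j'=j$.

(iv) Define the distance between two solutions to be
\[\|q-q'\|+\inf_\gamma\left(\|\nabla\gamma\|_2+\|\gamma\Psi-\Psi'\|_8\right).\]
Here $\gamma$ runs through the locally Lipschitz unitary isomorphisms between the
two bundles defined outside a finite set, and $\nabla$ is induced by $A$ and
$A'$. If the distance is zero, a minimizing sequence subconverges in $L^2_1$ to a
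parallel isomorphism taking $\Psi$ to $\Psi'$. Thus we have a metric on gauge
equivalence classes.

The subsequence in (iii) converges in this metric. Indeed, take the given
isomorphisms $\gamma_n$ outside balls of radius $\delta$ about the exceptional
points, and extend them inwards by radial parallel transport. Along a ray with
parameter $s$, the function $f=s|\nabla\gamma_n|$ satisfies
$|f'|\le Cs(|F_{A_n}|+|F_A|)$, norms being taken in normal coordinates. The
elementary inequality
\[\int_0^\delta f^2s\,ds\le\delta^2f(\delta)^2+\int_0^\delta(f')^2s^3\,ds\]
then gives $\limsup\|\nabla\gamma_n\|_2\le C\delta$. The spinor term is
controlled by the $L^\infty$ bound, and $\delta$ is arbitrary.

Admissibility is an open condition in this metric and Reality is a closed one.
It now follows from (iii) that $\pi$ is proper on small closed balls, that the
solutions on the bundles $E_i$ with $i\ge j$ form a closed set, and that each
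stratum inherits its usual topology.
\end{proof}

\section{Large perturbations}\label{sec:large}

The map $\mu$ has non-trivial zeros when there are two spinors, so the maximum
principle gives no bound on $\Psi$. The next proposition is a substitute.

\begin{prop}\label{prop:gap}
Let $\Gamma$ be a sufficiently large constant. Then for all sufficiently large
$t$, independently of $\eta$, every solution of \eqref{eq:mono} on any $E_j$ with
$\|\Psi\|_2^2\le\Gamma t$ is admissible and satisfies $\|\Psi\|_2^2<\Gamma t$.
The Real ones form a compact and open subset $\cK$ of $\pi^{-1}(0)$.
\end{prop}

\begin{proof}
We begin by solving $\mu(\psi)=i\omega\cdot1$ at a point where $\omega\ne0$.
Splitting $\psi$ along the two eigenspaces of $\rho(i\omega)$, we write it as a
pair $(\alpha,\alpha')$ of $2\times2$ matrices whose columns correspond to the
two spinors. The equation becomes
\[\alpha\alpha^*-\alpha'\alpha'^*=\gamma_0|\omega|\cdot1,\qquad
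\alpha\alpha'^*=0,\]
where $\gamma_0>0$ is a universal constant. The first condition makes $\alpha$
invertible, and the second then gives $\alpha'=0$. Hence
\begin{equation}\label{eq:vacuum}
\psi\psi^*=\gamma_0|\omega|\cdot1,\qquad
|\psi_1|^2=|\psi_2|^2=\gamma_0|\omega|.
\end{equation}

Let $\Gamma>2\gamma_0\int|\omega|$. Consider a sequence of solutions with
$t\to\infty$ and $\|\Psi\|_2^2\le\Gamma t$, and set $\psi:=\Psi/\sqrt t$. By
\eqref{eq:energy}, $\|\nabla_A\psi\|_2$ is bounded and $\|F_A^+\|_2=O(\sqrt t)$.
Thus $\psi$ is bounded in $L^4$, and
\[\mu(\psi)-i\omega\cdot1=(F_A^+-\eta\cdot1)/t\to0\quad\text{in $L^2$}.\]
On the set where $|\omega|\ge\delta$ and $|\psi|\le1/\delta$, the errors in
\eqref{eq:vacuum} therefore tend to zero in measure. The complement of this set
has uniformly small measure when $\delta$ is small, because the zeros of $\omega$
form a null set. The errors are bounded in $L^2$, so they tend to zero in $L^1$.
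This proves the first assertion, and with it the openness of $\cK$.

For $q=0$ the quartic term in the Weitzenb\"ock formula is $|\mu(\Psi)|^2\ge0$.
For fixed $t$ we thus have $\Delta|\Psi|^2\le C|\Psi|^2$, and an $L^2$ bound on
$\Psi$ implies an $L^\infty$ bound. Compactness of $\cK$ now follows from parts
(iii) and (iv) of the previous proof.
\end{proof}

\section{Reducibles}\label{sec:red}

\begin{prop}\label{prop:width}
Let $w$ be as in Lemma~\ref{lem:minimal}, and let $\kappa_1,\kappa_2$ be
$w$--minimal classes with $d(\kappa_1)=d(\kappa_2)=0$. Suppose $\xi\in\Lambda$
satisfies
\begin{equation}\label{eq:isolate}
G\cdot(\xi+G)<0\quad\text{for all non-zero $G\in\Lambda$ with $G\cdot w=0$}.
\end{equation}
Then $\xi\cdot(\kappa_2-\kappa_1)\le2\beta$.
\end{prop}

\begin{proof}
Suppose to the contrary that the index $r$ in Proposition~\ref{prop:moduli} is
positive.

(i) \emph{The fixed points.} Let $\Z/2$ act by $-1$ on $S_1^\pm$ and on the first
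copy of $\C^\nu$. This gives a splitting $P=P^+\oplus P^-$ into eigenspaces and
an isometric involution of $\cM$ for which $\pi$ is equivariant.

At a fixed point we have $q\in P^+$, and there is a unique parallel automorphism
of $E_j$ taking $(\Psi_1,\Psi_2)$ to $(-\Psi_1,\Psi_2)$. By uniqueness it is a
Real involution. It splits $E_j$ into Real line bundles $L_1\oplus L_2$, in which
$\Psi_1$ and $\Psi_2$ respectively take their values. Write
\[c_1(L_1)=\xi+G,\qquad c_1(L_2)=-G,\]
so that $j=G\cdot(\xi+G)$. The class $G$ is unchanged under convergence away from
a finite set. Hence the fixed point set is a topological disjoint union of
Hilbert manifolds $\cF_G$, indexed by the $G\in\Lambda$ with $G\cdot(\xi+G)\ge0$.
The zero set $R_G$ of $\pi:\cF_G\to P^+$ is the product of the irreducible
Abelian moduli spaces for the classes
\[\kappa_1+2G,\qquad\kappa_2-2G.\]
(Every such pair is admissible, since a non-trivial harmonic spinor is non-zero
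on a dense open set.)

Let $C_0$ be as in Lemma~\ref{lem:abelian} for both $S_1$ and $S_2$. If $t\ge1$
and $R_G\ne\emptyset$, that lemma bounds $|G\cdot\omega|$ independently of $t$
and $\eta$. Choose $\Gamma\ge2C_0$ and $t$ as in Proposition~\ref{prop:gap}, with
$t$ beyond the exceptional values for all $G$ satisfying this bound. Then choose
$\eta$ so that all the irreducible Abelian moduli spaces are regular. Every $R_G$
now lies in $\cK$, so only finitely many are non-empty, and the two factors of
each of these compute the invariants $\SW$. Since
$\SW(\kappa_1)=\SW(\kappa_2)=1$, the set $R_0$ consists of an odd number of
points.

(ii) \emph{If $\nu$ is large and $G\ne0$, then $R_G$ is null-homologous modulo
$2$ in $\cF_G$.} We may assume $R_G\ne\emptyset$. By \eqref{eq:isolate} we have
$G\cdot w\ne0$. Suppose $G\cdot w<0$, the other case being symmetric. By
minimality $\SW(\kappa_1+2G)=0$. Writing $R_G=R'\times R''$, we conclude that
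$R'$ bounds a singular chain in the orbit space $\cB^*$ of Real pairs $(A,\psi)$
on $L_1$.

Given such a pair and $x\in M$, there is a Real map $k':S_1^+\to\C$ such that
$(\nabla_A^*\nabla_A+1)^{-1}(k'\psi)$ is non-zero at $x$. This is because the
Green's kernel with pole at $x$ vanishes on no open set, and every bundle map is
a complex linear combination of Real ones. The chain is compact. So for large
$\nu$ there is a single Real map $k_1:S_1^+\to\C^\nu$ for which
$\Phi=(\nabla_A^*\nabla_A+1)^{-1}(k_1\psi)$ is nowhere zero, for every pair in
the chain. On the first copy of $\C^\nu$ put
\[u=|\Phi|^{-2}(D_A\psi)\otimes\Phi^*,\qquad
v=|\Phi|^{-2}\left(F_A^+-\mu(\psi)-\eta+it\omega\right)\cdot1,\]
and let $u,v$ be zero on the other summands of $H$. These expressions are Real
and gauge invariant, depend continuously on the pair, and vanish on $R'$. With
$q=(u,v,k_1)\in P^+$, the sum of $(A,\psi)$ and any element of $R''$ is an
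admissible solution of \eqref{eq:pert}.

We have produced a chain in $\cF_G$ whose boundary is a copy of $R_G$ lying over
$(0,0,k_1)$. Scaling $k_1$ to zero moves this copy onto $R_G$, which proves the
claim. Note that increasing $\nu$ does not alter $\pi^{-1}(0)$.

(iii) \emph{Localization.} Choose a finite-dimensional subspace
$V=V^+\oplus V^-$ of $P^+\oplus P^-$ such that $\pi$ is transverse to $V$ at the
points of $R_0$, and such that $V^+$ satisfies the conclusion of
Lemma~\ref{lem:thicken} for each $\cF_G$ with $G\ne0$. Then $Z:=\pi^{-1}V$ is a
locally compact space with involution. Let $Z^f$ be its fixed point set, and let
$h$ be the generator of $H^1(\RP^\infty)$.

The set $\cK$ is compact, invariant, and open in the zero set of $\pi:Z\to V$.
The part of the pull-back of the equivariant Thom class of $V$ which is supported
on $\cK$ is therefore a class
\[\theta\in H^{\dim V}_{c,\Z/2}(Z).\]
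By the choice of $V^+$, its restriction to $Z^f$ is $h^{\dim V^-}\theta_0$, where
$\theta_0\in H^{\dim V^+}_c(Z^f)$ is the sum of the point classes of $R_0$.

Near $R_0$, the space $Z$ is a manifold of dimension $r+\dim V$ in which $Z^f$
has codimension $r+\dim V^-$. The sum $\theta'\in H^{r+\dim V}_{c,\Z/2}(Z)$ of
the equivariant point classes of $R_0$ therefore restricts to
$h^{r+\dim V^-}\theta_0$. So $\theta'-h^r\theta$ comes from a compactly supported
class on the free part $Z\setminus Z^f$. Any such class is annihilated by a power
of $h$, hence
\[h^b\theta'=h^{b+r}\theta\]
for some $b$. Restrict this identity to $Z_b:=(Z\times S^b)/(\Z/2)$. The right
hand side becomes zero, since $r\ge1$ and $h^{b+1}=0$ on $\RP^b$. The left hand
side becomes a sum of point classes, one on each component of $R_0\times\RP^b$.

To finish, let $Q:=P^+\oplus(P^-)^{b+1}$ and let $\cN$ be the quotient of
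\[\Big\{(z,y,q_+,q_0,\dots,q_b)\in\cM\times S^b\times Q\;\Big|\;
\pi(z)-q_+-\sum y_iq_i\in V\Big\}\]
by the free involution acting on $z$ and $y$. For each $y$ the map
$q_++\sum y_iq_i$ is a surjection $Q\to P$. It follows from
Proposition~\ref{prop:moduli} that $\cN\to Q$ is a stratified Fredholm map of
index $r+\dim V+b$. Its zero set is $Z_b$, and it is a submersion along
$R_0\times\RP^b$. By Lemma~\ref{lem:parity}, $R_0$ has an even number of points.
This contradicts (i).
\end{proof}

\section{A manifold with involution}\label{sec:double}

Let $X,a,g,p$ be as in Theorem~\ref{thm:ineq}, and set
\[m:=2g+2,\qquad N:=a^2-4p-2m.\]
The theorem asserts that $N\le2m+10$, so we may assume $N\ge4$. Blow up the $p$
double points and $N$ further points of the surface. This gives an embedded
surface $C$ of genus $g$ in $X':=X\#(p+N)\CPb$, with
\[[C]=a-\sum_{j=1}^Nf_j-2\sum_{k=1}^pf'_k,\qquad C^2=2m.\]
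The exceptional sphere $f_j$ meets $C$ once and $f'_k$ meets it twice, all
intersections being positive.

Let $\Sigma$ be the curve $y^2=P_1(x)P_2(x)$, where $P_1,P_2$ have degree $g+1$
and their product has simple roots. It has genus $g$, and the involution
$y\mapsto-y$ has $m$ fixed points. The function $\varphi:=y/P_1(x)$ is odd under
this involution and has degree $g+1$. Its zeros and poles are simple and are
precisely the fixed points.

Let $\iota$ act on $\Sigma\times S^2$ through the first factor, and let $\Sigma'$
be the graph of $\bar\varphi$. Then $(\Sigma')^2=-m$, and $\Sigma'$ meets
$\iota\Sigma'$ in $m$ fixed points, each with sign $-1$. Near such a point, with
$\varphi^{\pm1}$ as coordinate on $\Sigma$, the involution is linear and
$\Sigma'$ is the graph of an isomorphism between its two eigenspaces. We can
therefore identify a neighbourhood of the point with an open set in $\C^2$, in
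such a way that $\iota$ is complex conjugation and $\Sigma'$ is the line
$z_2=iz_1$. This identification preserves orientation, because that line also
meets its image with sign $-1$.

Blow up the $m$ points in these coordinates. Blow up three further fixed points
as well, again in oriented coordinates in which $\iota$ is conjugation. We obtain
an involution of
\[Y:=(\Sigma\times S^2)\#(m+3)\CPb\]
which acts as a reflection on each exceptional sphere $e_1,\dots,e_{m+3}$. The
proper transform $C'$ of $\Sigma'$ has square $-2m$ and is disjoint from
$\iota C'$. For $l\le m$ the sphere $e_l$ meets each of $C'$ and $\iota C'$ once.
The last three spheres meet neither.

Let $M$ be obtained from $Y$ by removing tubular neighbourhoods of $C'$ and
$\iota C'$ and gluing in two copies of the exterior of $C$ in $X'$. We use an
orientation reversing isomorphism of circle bundles for the first copy, and its
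composite with $\iota$ for the second. Then $\iota$ extends to $M$ by exchanging
the copies.

To describe $\Lambda$, give the group
\[H_2(X';\Z)\oplus\Z e_1\oplus\dots\oplus\Z e_{m+3}\]
the form which is \emph{twice} the intersection form on the first summand and
the intersection form of $Y$ on the others. Define a homomorphism $\epsilon$ from
this group to $\Z$ by $\epsilon(y)=y\cdot C$ on $H_2(X';\Z)$, by
$\epsilon(e_l)=1$ for $l\le m$, and by $\epsilon(e_l)=0$ for $l>m$. Let
$\mathcal L$ be the negative definite lattice of all
\begin{equation}\label{eq:x}
x=\sum y_jf_j+\sum y'_kf'_k+\sum z_le_l\quad\text{with $\epsilon(x)=0$}.
\end{equation}
Choose $\alpha,w_0\in H_2(X;\Z)$ with $\alpha\cdot a=1$, $w_0\cdot a=0$ and
$w_0\ne0$.

\begin{prop}\label{prop:double}
The pair $(M,\iota)$ satisfies the assumptions of Section~\ref{sec:real}, with
\[\beta=m,\qquad\sigma(M)=1-m-2p-2N.\]
There is a homomorphism $\ker\epsilon\to\Lambda$, $x\mapsto\hat x$, which
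preserves the forms and has the following properties.
\begin{itemize}
\item[(i)] The class $w:=\hat w_0$ has positive square, and $\mathcal L$ is
mapped isomorphically onto the orthogonal complement of $w$ in $\Lambda$.
\item[(ii)] For $i\ne j$, the images of
\[f_i-f_j,\qquad f'_k-f_i-f_j,\qquad e_l-f_j\ \ (l\le m),\qquad e_l\ \ (l>m)\]
are sphere classes.
\end{itemize}
\end{prop}

\begin{proof}
The sphere $f_1$ shows that the exterior of $C$ has $H_1=0$. The first homology
of the exterior of $C'\cup\iota C'$ is carried by its boundary, because
$H_1(C')\to H_1(Y)$ is onto. Hence $H_1(M;\Z)=0$.

An invariant spin structure on $\Sigma\times S^2$ gives a Real spin$^c$ structure,
since the fixed point set has codimension $2$. By equivariant connected sum we
get one on $Y$ (see \cite{Ba}). The underlying spin$^c$ structure extends from
the boundary over the first copy of the exterior of $C$, because the obstruction
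lies in $H^3(\cdot,\partial)=H_1=0$. We use the conjugate extension over the
second copy. Thus $\Lambda$ contains a characteristic element.

Additivity of the signature and the Euler characteristic gives the stated value
of $\sigma(M)$, and $b_2(M)=1+3m+2p+2N$. So $b^+(M)=m+1$. The fixed surface has
Euler characteristic $m-3$, and the Lefschetz formula yields
\[\operatorname{rank}\Lambda=m+p+N+3=\operatorname{rank}\mathcal L+1.\]

Let $x=y+z\in\ker\epsilon$, with $y\in H_2(X';\Z)$. Represent $y$ by a surface
transverse to $C$, and $z$ by exceptional spheres. Their parts in the two
exteriors are bounded by meridians. If the $e_l$ are suitably oriented, the
condition $\epsilon(x)=0$ says that the meridians in the first neck cancel in
pairs. Join these by annuli which fibre over arcs in $[0,1]\times C$. In the
second neck and the second copy of the exterior, use minus the image under
$\iota$. The result is an anti-invariant cycle, whose class we call $\hat x$.

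Generic arcs in $[0,1]\times C$ are disjoint, so $\hat x\cdot\hat x'=x\cdot x'$,
whatever choices are made. By the rank computation, the images of $w_0$ and
$\mathcal L$ span $\Lambda\otimes\Q$. It follows that $\hat x$ is independent of
the choices and additive in $x$, and that $\Lambda$ has exactly one positive
eigenvalue.

An element of $\Lambda$ orthogonal to $w$ is the image of a vector \eqref{eq:x}
with rational coefficients. The classes $f_j-\alpha$ and $f'_k-2\alpha$ can be
represented in the first copy of the exterior of $C$. Their products with the
given element are $-y_j$ and $-y'_k$. The product with the image of
$e_l-\epsilon(e_l)\alpha$ is $-z_l$. So all the coefficients are integers, which
proves (i).

As for (ii), tubing along arcs in $C$ turns $f_i-f_j$ and $f'_k-f_i-f_j$ into
embedded spheres in the exterior of $C$. For $e_l-f_j$, the cycle constructed
above is itself an embedded sphere of square $-3$ on which $\iota$ acts as a
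reflection. The case of $e_l$ with $l>m$ is clear.
\end{proof}

\section{Proof of Theorem~\ref{thm:ineq}}\label{sec:proof}

Choose the sign of $\omega$ so that $w\cdot\omega>0$. From now on,
\emph{minimal} means $w$--minimal. By a \emph{move} we mean the addition of an
even multiple of one of the classes in Proposition~\ref{prop:double}(ii). By
Lemma~\ref{lem:spheres}, a move takes a minimal class to a minimal class provided
the result has $d\ge0$.

\subsection{Choosing a minimal class}

By \emph{coordinates} for $c\in\Lambda$ we mean rational numbers $U_j,U'_k,W_l$
such that
\[c\cdot\hat x=2\sum U_jy_j+2\sum U'_ky'_k+\sum W_lz_l\]
for all $x$ as in \eqref{eq:x}. The right hand side is determined by $c$ up to a
multiple of $\epsilon$. In particular, the $U_j$ can be shifted by a common
constant. We give $c+2\hat x$ the coordinates $(U-2y,U'-2y',W-2z)$. Then
\begin{equation}\label{eq:square}
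c^2\ge-2\sum U_j^2-2\sum(U'_k)^2-\sum W_l^2,
\end{equation}
because $w^2>0$, and a move changes both sides by the same amount.

Let $c$ be a minimal class for which $d(c)$ is as large as possible. No move can
increase $d$, so $|c\cdot T|\le-T^2$ for each of our sphere classes $T$. This
means that for $i\ne j$,
\begin{equation}\label{eq:bounds}
\begin{gathered}
|U_i-U_j|\le2,\qquad|U'_k-U_i-U_j|\le3,\\
|W_l-2U_j|\le3\quad(l\le m),\qquad|W_l|\le1\quad(l>m).
\end{gathered}
\end{equation}
As $c$ is characteristic, the first of these four quantities is an even integer
and the others are odd integers. We can therefore normalize the coordinates so
that $s\le N/2$ of the $U_j$ equal $2\delta$, for some $\delta=\pm1$, and the
rest vanish. All $U'_k$ and $W_l$ are then odd. Among all such $c$ we choose one
with $s$ as large as possible.

\begin{lemma}\label{lem:dim}
If $s\le N/2-2$ then $d(c)\ge N/4-s-3/2$.
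\end{lemma}

\begin{proof}
Choose $i\ne j$ with $U_i=U_j=0$. By \eqref{eq:bounds}, each $U'_k$ and $W_l$ is
$\pm1$ or $\pm3$. If $U'_k=\pm3$, a move along $f'_k-f_i-f_j$ changes
$(U'_k,U_i,U_j)$ into $\pm(1,2,2)$. If $W_l=\pm3$, a move along $e_l-f_j$ changes
$(W_l,U_j)$ into $\pm(1,2)$. Neither move changes $d$. The new class thus
satisfies \eqref{eq:bounds} as well, and the number of its non-zero $U_j$ is
$s+2$ or $s+1$. This contradicts the choice of $s$.

Hence all $U'_k$ and $W_l$ are $\pm1$, and \eqref{eq:square} gives
\[c^2-\sigma(M)\ge-8s-2p-(m+3)-(1-m-2p-2N)=2N-8s-4.\qedhere\]
\end{proof}

\subsection{Two distant minimal classes}

\begin{lemma}\label{lem:far}
Let $\ell\ge0$ be an integer with $2\ell\le d(c)$ and $s+\ell\le N/2$. Then
\[2s+4\ell\le m.\]
\end{lemma}

\begin{proof}
A move along $f_i-f_j$ changes $(U_i,U_j)=(0,0)$ into $(2,-2)$ and lowers $d$ by
$2$. After $\ell$ such moves we have a minimal class for which $s+\ell$ of the
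$U_j$ equal $2\delta$, another $\ell$ equal $-2\delta$, and the rest vanish. Any
transposition of the $U_j$ is a move which preserves $d$.

Let $I\subset\{1,\dots,N\}$ have $\lfloor N/2\rfloor$ elements. We can place all
the positive entries inside $I$ and all the negative ones outside, or the other
way round. Call the resulting minimal classes $\kappa_2$ and $\kappa_1$,
respectively. The two values of $\sum_{j\in I}U_j$ differ by $2s+4\ell$.

The last three coordinates $W_l$ are still $\pm1$. Replacing one of them by
$2k+1$ is a move which lowers $d$ by $k(k+1)/2$. By Gauss's theorem every
non-negative integer is a sum of three triangular numbers. We can therefore
arrange that $d(\kappa_1)=d(\kappa_2)=0$ without changing the $U_j$.

Let $\xi\in\Lambda$ be the image of $\sum_{j\in I}(f_j-\alpha)$. For
$x\in\mathcal L$ we have $\xi\cdot\hat x=-2\sum_{j\in I}y_j$. Hence
\[\xi\cdot(\kappa_2-\kappa_1)=2(2s+4\ell),\]
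and
\[-\hat x\cdot(\xi+\hat x)=2\sum_{j\in I}y_j(y_j+1)+2\sum_{j\notin I}y_j^2
+2\sum(y'_k)^2+\sum z_l^2.\]
Every term on the right is non-negative. If all of them vanish then $-x$ is a sum
of distinct $f_j$, and $\epsilon(x)=0$ forces $x=0$. By
Proposition~\ref{prop:double}(i), condition \eqref{eq:isolate} holds. The lemma
now follows from Proposition~\ref{prop:width}, since $\beta=m$.
\end{proof}

It remains to combine the two lemmas. If $s>N/2-2$, then Lemma~\ref{lem:far} with
$\ell=0$ gives $N<m+4$. Otherwise take
\[\ell:=\min\left(\lfloor N/2\rfloor-s,\;\lfloor d(c)/2\rfloor\right).\]
If $\ell$ equals the first of these numbers, then $m\ge2(s+\ell)\ge N-1$. If it
equals the second, then Lemma~\ref{lem:dim} gives
\[m\ge2s+2(d(c)-1)\ge N/2-5.\]
In every case $N\le2m+10$, so that
\[a^2=4p+2m+N\le4p+4m+10=4p+8g+18.\]
This proves the theorem.\qed

\end{document}
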